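\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}

\title[A connection problem for the six-vertex model]{A connection problem for the six-vertex model and the formulas of Baxter and Jimbo--Miwa}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The antiferroelectric six-vertex model has two expansions in the loops of the critical random-cluster model. Their comparison is a connection problem for the affine Weyl group of type $A_1$, which we solve.

At a single site the solution is a theta function, so the height is a discrete Gaussian. This proves Baxter's formulas for the staggered polarisation, and for the spontaneous magnetisation and latent heat of the square lattice Potts model at its transition point, for all $Q>4$. For a box the solution is a trace of vertex operators. This proves the Jimbo--Miwa formula for all local probabilities of the flat Gibbs state, for all $\Delta<-1$.
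\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
In \cite{B1} Baxter obtained a product formula for the staggered polarisation of the six-vertex model in its antiferroelectric phase. From it he deduced the latent heat of the $Q$-state Potts model for $Q>4$ \cite{B2}, and he later found the jump of the magnetisation with corner transfer matrices \cite{B3}. With $\sqrt Q=2\cosh\lambda$ these two quantities are
\begin{equation}\label{intro}
2\bigl(1+Q^{-1/2}\bigr)\tanh\frac{\lambda}{2}\prod_{j\geq1}\tanh^2(j\lambda)
\qquad\text{and}\qquad
\prod_{j\geq1}\frac{1-e^{-(4j-2)\lambda}}{1+e^{-4j\lambda}}.
\end{equation}
Jimbo, Miwa and their collaborators \cite{DFJMN,JMMN,JM} extended the corner transfer matrix method to all local correlations. They identified the state space of a half-line with a level one module of $U_q(\widehat{\mathfrak{sl}}_2)$, and the correlations with traces of vertex operators. This identification is a hypothesis, as are the infinite volume limits and analyticity properties on which the method rests.

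On the rigorous side, the transition was shown to be discontinuous for large $Q$ in \cite{KS}. Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT} did this for all $Q>4$ and computed the correlation length; see also \cite{DLM,RS}. Glazman and Peled \cite{GP} constructed and classified the flat Gibbs states of the six-vertex model. These results show that the two jumps are positive but do not evaluate them. The polarisation and the correlations along one row have also been derived from the Bethe ansatz for the periodic spin chain \cite{IKMT,KMT}, using a condensation property of Bethe roots that was proved in \cite{Ko}. That approach does not address the Potts magnetisation or the law of the heights in a box. To my knowledge \eqref{intro} and the Jimbo--Miwa description of the Gibbs state have remained unproved.

In this paper we prove both, in the whole antiferroelectric phase. The results are threefold. Firstly, the height at a site is exactly a discrete Gaussian (Theorem \ref{gauss}). Secondly, Baxter's three formulas hold (Theorem \ref{baxter} and Corollary \ref{potts}). Thirdly, the probability of any configuration in any box is given by a trace of vertex operators (Theorem \ref{main}).

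The method resembles Stokman's solution \cite{St} of the connection problem for quantum affine KZ equations. He views the spin representation as a principal series module, builds power series solutions adapted to each asymptotic sector, and compares the sectors by a Weyl group cocycle which reduces to rank one and is expressed in theta functions. We work with the Gibbs state itself, with the representation parameter as the variable. Let $z$ be conjugate to the height. The loop expansion with wired boundary conditions is triangular at $z=\infty$ and is invariant under one reflection of $z$. The expansion with free boundary conditions is triangular at $z=0$ and is invariant under another. The two reflections generate an affine Weyl group, and invariance under this group determines the state. No theorem of \cite{St} is used directly, and no complex Boltzmann weights occur.

Several ingredients come from elsewhere. The loop expansion is due to Baxter, Kelland and Wu \cite{BKW}, and the freedom to orient loops with either bias was exploited in \cite{ADW,GP,RS}. The map from annular link patterns to the spin representation goes back to \cite{MS,GL}. Weyl group symmetries of traces of intertwiners were studied in \cite{EK,EV}.

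In Section \ref{sec2} we state the results and solve the connection problem at one site, which suffices for Baxter's formulas. In Section \ref{sec3} we treat the general connection problem, and in its last subsection we deduce the Jimbo--Miwa formula.

\section{The connection problem for the six-vertex and Potts models}\label{sec2}
\subsection{The six-vertex model}
Fix $\lambda>0$ and $0<u<1$, and set
\[
x=e^{-\lambda},\qquad a=\sinh((1-u)\lambda),\qquad b=\sinh(u\lambda),\qquad c=\sinh\lambda .
\]
Up to a common factor these are all positive triples with $a+b<c$. The anisotropy is $\Delta=-\cosh\lambda$. We write $(y;p)_\infty=\prod_{j\geq0}(1-yp^j)$.

A site of $\mathbb Z^2$ is even or odd according to the sum of its coordinates. A {\it height function} assigns to each site $f$ an integer $h(f)$ of the same parity, such that neighbouring heights differ by one. Label the corners of a unit square NE, NW, SW, SE. The square has weight $a$ if the heights at NE and SW differ, weight $b$ if the heights at NW and SE differ, and weight $c$ otherwise. We write $w_B(h)$ for the product of the weights of the squares in a region $B$. Gibbs measures are defined with respect to these weights.

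\begin{thm}[{\cite[Thm. 2]{GP}}]\label{GPthm}
For $j\in\mathbb Z$ the finite volume measures with boundary values in $\{j,j+1\}$ converge, along any sequence of domains increasing to $\mathbb Z^2$, to a Gibbs measure $\mu_j$. The $\mu_j$ are exactly the extremal Gibbs measures that are invariant under parity preserving translations. Under $\mu_j$ there is almost surely no infinite path of diagonal steps on which $h$ avoids $\{j,j+1\}$.
\end{thm}

Put $\mathbf e=(1,0)$. The weights and the boundary values defining $\mu_j$ are preserved by
\begin{equation}\label{sym}
h\mapsto 2j+1-h(\,\cdot+\mathbf e),
\end{equation}
hence so is $\mu_j$. We write $\mu=\mu_0$ and call it the flat state.

\subsection{The loop representation}\label{loops}
Deform the unit squares into rhombi with angle $u\pi$ at NE and SW. A {\it tile} is a pair of circular strands in a rhombus which join midpoints of sides and meet the sides at right angles. It either cuts off NE and SW and has weight $a$, or cuts off NW and SE and has weight $b$.

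The even sites and the diagonals between them form a square lattice $\mathbb L$. Call an edge of $\mathbb L$ open if no strand crosses it. Let $\phi$ be the wired random-cluster measure on $\mathbb L$ with cluster weight
\[
Q=(x+x^{-1})^2>4,
\]
and with $p/(1-p)$ equal to $\sqrt Q\,b/a$ on the SW--NE edges and to $\sqrt Q\,a/b$ on the others. These are the critical parameters.

The measure $\phi$ is translation invariant on $\mathbb L$, is tail trivial and satisfies the DLR equations \cite[Ch. 4]{Gr}. Almost surely it has an infinite open cluster and only finite dual clusters; see \cite{DGHMT} for $u=\frac12$ and \cite{DLM} in general. So the strands form finite loops, and the number $L(f)$ of loops surrounding a site $f$ is finite. It vanishes exactly when $f$ belongs to the infinite cluster. Given the tiles outside a box, the tiles inside have probability proportional to
\begin{equation}\label{dlr}
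\Bigl(\prod\text{tile weights}\Bigr)\cdot\sqrt Q^{\,\#\{\text{loops meeting the box}\}}.
\end{equation}

Give the loops independent signs $s=\pm1$ with probabilities $x^{-s}/\sqrt Q$. Let $h(f)$ be the sum of the signs of the loops surrounding $f$. This is a height function. To a piece of strand with a designated higher side we assign the {\it turning weight}
\begin{equation}\label{turn}
x^{-\vartheta/2\pi},
\end{equation}
where $\vartheta$ is its total turning angle, counted positively towards the higher side. A loop with sign $s$ has turning weight $x^{-s}$.

Fix the heights on one rhombus and sum, over the compatible tiles, the tile weight times the turning weights. The result is $a$, $b$, or one of
\begin{equation}\label{cweight}
ax^{-u}+bx^{1-u}=c=ax^{u}+bx^{u-1},
\end{equation}
so it is the six-vertex weight \cite{BKW}.

The following coupling is due to Glazman and Peled. We recall how it follows from Theorem \ref{GPthm}.

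\begin{prop}\label{coupling}
The law of $h$ is $\mu$.
\end{prop}
\begin{proof}
Multiplying \eqref{dlr} by the probabilities of the signs replaces each factor $\sqrt Q$ by the turning weight of the loop. Split this weight into its parts inside and outside the box and sum over the tiles inside. This shows that the law of $h$ is a Gibbs measure.

Realise the signs by attaching independent signs to the edges of $\mathbb Z^2$ and letting each loop use the lexicographically first edge that it crosses. Changing finitely many tiles and signs changes $h$ at finitely many sites. Hence the law of $h$ is tail trivial. It is invariant under parity preserving translations, so it equals some $\mu_j$.

Since $h=0$ on the infinite cluster, $j\in\{-1,0\}$. The signs are biased upwards, so $h>0$ has probability greater than $\frac12$ at an odd site, while $h<-1$ has probability at most $\frac12$ at an even site. For $j=-1$ these two probabilities would be equal by \eqref{sym}. Thus $j=0$.
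\end{proof}

\subsection{The connection problem at one site}
\begin{thm}\label{gauss}
For every site $f$ and every integer $k$ of the parity of $f$,
\[
\mu(h(f)=k)=\frac{x^{k(k-1)}}{Z},\qquad Z=\sum_{j\geq0}x^{j(j+1)}=\frac{(x^4;x^4)_\infty}{(x^2;x^4)_\infty}.
\]
\end{thm}
\begin{proof}
Write $p_f(k)=\mu(h(f)=k)$. Given the loops, $h(f)$ is a sum of $L(f)$ independent signs. Reversing all of them gives
\begin{equation}\label{s1}
p_f(-k)=x^{2k}p_f(k).
\end{equation}
By \eqref{sym} we have $p_f(k)=p_{f+\mathbf e}(1-k)$. So \eqref{s1} at the site $f+\mathbf e$ reads
\begin{equation}\label{s0}
p_f(1+k)=x^{2k}p_f(1-k).
\end{equation}
Therefore $p_f(k+2)=x^{2k+2}p_f(-k)=x^{4k+2}p_f(k)$, and $p_f(k)$ is proportional to $x^{k(k-1)}$. For either parity, $k(k-1)$ runs once through the numbers $j(j+1)$ with $j\geq0$. The product formula for $Z$ is Gauss' identity.
\end{proof}

For $z>0$ we obtain
\begin{equation}\label{gen}
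\mathbb E\Bigl[\Bigl(\frac{z/x+x/z}{\sqrt Q}\Bigr)^{L(f)}\Bigr]=\mathbb E\bigl[z^{h(f)}\bigr]=\frac1Z\sum_{k\equiv f}x^{k(k-1)}z^k,
\end{equation}
where $k$ runs over the integers of the parity of $f$. Hence $L(f)$ has all exponential moments, and \eqref{gen} holds for all $z\in\mathbb C^\times$.

\subsection{Baxter's formulas}
Let $f$ be an even site. Let $e_1$ and $e_2$ be edges of $\mathbb L$ in the two different directions.

\begin{thm}\label{baxter}
For all $\lambda>0$ and $0<u<1$,
\begin{align}
P_0:=\mathbb E\bigl[h(f+\mathbf e)-h(f)\bigr]&=\prod_{j\geq1}\tanh^2(j\lambda),\label{pol}\\
\phi(f\leftrightarrow\infty)&=\prod_{j\geq1}\frac{1-x^{4j-2}}{1+x^{4j}},\label{mag}\\
\phi(e_1\text{ open})+\phi(e_2\text{ open})&=1+\frac{2ab}{c}\,P_0.\label{edge}
\end{align}
\end{thm}
\begin{proof}
By \eqref{sym}, Theorem \ref{gauss} and Jacobi's identity,
\[
P_0=1-2\,\mathbb E[h(f)]=\frac1Z\sum_{j\geq0}(-1)^j(2j+1)x^{j(j+1)}=\frac{(x^2;x^2)_\infty^3}{Z}=\frac{(x^2;x^2)_\infty^2}{(-x^2;x^2)_\infty^2}.
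\]
This is \eqref{pol}. Setting $z=ix$ in \eqref{gen} gives
\[
\phi(L(f)=0)=\frac1Z\sum_{m\in\mathbb Z}(-1)^mx^{4m^2}=\frac{(x^4;x^4)_\infty}{Z\,(-x^4;x^4)_\infty},
\]
which is \eqref{mag}.

Let $p_a$ and $p_b$ be the probabilities that a square is of type $a$ and $b$. Let $p_+$ and $p_-$ be the probabilities that it is of type $c$ with the odd corners higher and lower respectively. By \eqref{sym} these numbers are the same for all squares. The mean height of the odd corners minus that of the even corners is $0$ for types $a$ and $b$ and $\pm1$ for type $c$. Hence $p_+-p_-=P_0$.

An edge is open when the tile cuts off the odd corners. Given $h$, the probability of a tile is proportional to its weight times its turning weights. So the left hand side of \eqref{edge} equals
\[
p_a+p_b+p_+\frac{bx^{u-1}+ax^{-u}}{c}+p_-\frac{bx^{1-u}+ax^{u}}{c}.
\]
By \eqref{cweight} the two numerators are $c+2ab$ and $c-2ab$.
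\end{proof}

\begin{cor}\label{potts}
Consider the square lattice Potts model with $Q\geq5$ states and Hamiltonian $-\sum\delta_{\sigma_i,\sigma_j}$, at the transition point $e^{\beta}=1+\sqrt Q$. Its latent heat per site and its spontaneous magnetisation are given by \eqref{intro}.
\end{cor}
\begin{proof}
Take $u=\frac12$, so that $p=\sqrt Q/(1+\sqrt Q)$ and $2ab/c=\tanh(\lambda/2)$. In the Edwards--Sokal coupling \cite{Gr} the magnetisation is $\phi(f\leftrightarrow\infty)$, and two neighbouring spins agree with probability $p^{-1}$ times the edge density. The latent heat is the difference between the energies of the wired and free states. By \eqref{edge} and duality their edge densities are $\frac12\pm\frac12\tanh(\lambda/2)P_0$. There are two edges per site.
\end{proof}

\subsection{Vertex operators and the Jimbo--Miwa formula}\label{VO}
Put $q=-x$. Let $U=U_q(\widehat{\mathfrak{sl}}_2)$ have generators $e_j,f_j,t_j^{\pm1}$ ($j=0,1$). The coproduct is
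\[
e_j\mapsto e_j\otimes1+t_j\otimes e_j,\qquad f_j\mapsto f_j\otimes t_j^{-1}+1\otimes f_j,\qquad t_j\mapsto t_j\otimes t_j .
\]
It acts on $\mathbb C^2=\mathbb Cv_+\oplus\mathbb Cv_-$ by $t_1v_\pm=t_0^{-1}v_\pm=q^{\pm1}v_\pm$, $e_1v_-=f_0v_-=v_+$ and $f_1v_+=e_0v_+=v_-$, the other actions being zero.

For $i=0,1$ let $V(\Lambda_i)$ be the irreducible level one module with highest weight vector $|i\rangle$. Let $D$ be its principal grading, so $D|i\rangle=0$ and $[D,f_j]=f_j$. Let $P_k$ be the projection on the subspace where $t_1=q^k$. We use the following standard facts \cite{DFJMN,JM}.
\begin{enumerate}
\item[(V1)] $P_k=0$ unless $k\equiv i$ mod $2$, and then $\Tr(P_ky^D)=y^{k(k-1)/2}/(y^2;y^2)_\infty$.
\item[(V2)] $V(\Lambda_i)$ has a positive definite inner product with $\||i\rangle\|=1$, $t_j^\dagger=t_j$ and $f_j^\dagger=qt_j^{-1}e_j$.
\item[(V3)] There are unique intertwiners $\sum_\pm\Phi_\pm\otimes v_\pm$ from $V(\Lambda_i)$ to $V(\Lambda_{1-i})\otimes\mathbb C^2$, the target being completed in the grading, with $\langle1|\Phi_-|0\rangle=\langle0|\Phi_+|1\rangle=1$. Put $\Phi_\epsilon(\zeta)=\zeta^D\Phi_\epsilon\zeta^{-D}$.
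\item[(V4)] The matrix elements of $\Phi_\epsilon(\zeta_1)\Phi_{\epsilon'}(\zeta_2)$ converge for $|\zeta_2/\zeta_1|<x^{-1}$. With $g=(q^2;q^4)_\infty/(q^4;q^4)_\infty$ we have $g\sum_\epsilon\Phi_{-\epsilon}(\zeta/x)\Phi_\epsilon(\zeta)=1$.
\item[(V5)] For $x<|\zeta_2/\zeta_1|<x^{-1}$ each product $\Phi_\epsilon(\zeta_2)\Phi_{\epsilon'}(\zeta_1)$ is a linear combination of the products $\Phi_\delta(\zeta_1)\Phi_{\delta'}(\zeta_2)$. The coefficients are entries of the $R$-matrix.
\end{enumerate}
Set $\Psi_\epsilon=g^{1/2}\Phi_\epsilon$, and complete the $V(\Lambda_i)$ to Hilbert spaces. For the boundedness of vertex operators compare \cite{E}.

\begin{lem}\label{bounded}
We have $\Psi_\epsilon x^D=x^D\Psi_{-\epsilon}^\dagger$ and $\sum_\epsilon\Psi_\epsilon^\dagger\Psi_\epsilon=1$. For $0\leq s\leq1$ the operator $x^{-sD}\Psi_\epsilon x^{sD}$ extends to a contraction.
\end{lem}
\begin{proof}
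Taking adjoints in the intertwining relations shows that the operators $x^D\Phi_{-\epsilon}^\dagger x^{-D}$ satisfy the conditions in (V3). This gives the first identity, and (V4) then gives the second. So $x^{-sD}\Psi_\epsilon x^{sD}$ is a contraction for $\Re s=0$ and $\Re s=1$. Apply the three lines theorem to its matrix elements between finite sums of homogeneous vectors.
\end{proof}

Let $B=[0,l]\times[0,m]$ with $l\geq1$ and $m\geq0$, and put $n=l+m$. List the boundary sites counterclockwise as $f_0=(0,0),f_1,\ldots,f_{2n-1}$. For $m=0$ the box is a slit, which is traversed twice.

Let $\theta_j\pi$ be the exterior angle of the deformed box at $f_j$. Thus $\theta_j=1-u$ at the SW and NE corners, $\theta_j=u$ at the other two corners, and $\theta_j=0$ elsewhere. At the two tips of a slit $\theta_j=1$.

For integers $\eta_0,\eta_1,\ldots,\eta_{2n}=\eta_0$ with $\eta_0$ even and $\epsilon_j:=\eta_j-\eta_{j-1}=\pm1$, define
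\begin{equation}\label{trace}
T(\eta)=\Tr_{V(\Lambda_0)}\bigl(P_{\eta_0}\,x^{\theta_0D}\,\Psi_{\epsilon_1}\,x^{\theta_1D}\,\Psi_{\epsilon_2}\cdots x^{\theta_{2n-1}D}\,\Psi_{\epsilon_{2n}}\bigr).
\end{equation}
The operator is of trace class by (V1). The four factors $x^{\theta_jD}$ at the corners are Baxter's corner transfer matrices. For a height function $h_0$ on $B$ write $\partial h_0=(h_0(f_j))_j$.

\begin{thm}\label{main}
For all $\lambda>0$, $0<u<1$ and every box $B$ there is a constant $Z_B\neq0$ such that
\[
\mu\bigl(h|_B=h_0\bigr)=Z_B^{-1}\,w_B(h_0)\,T(\partial h_0)
\]
for all height functions $h_0$ on $B$.
\end{thm}

The proof is given in Subsection \ref{link}. For $m=0$ we can move the second factor $x^D$ to the left by Lemma \ref{bounded}, and summing over $h_0$ then gives $Z_B=\Tr x^{2D}$. This yields the following.

\begin{cor}\label{row}
The $\mu$-probability that $h(0,0)=k$ and $h(j,0)-h(j-1,0)=\epsilon_j$ for $1\leq j\leq l$ is
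\[
\frac{\Tr_{V(\Lambda_0)}\bigl(P_k\,x^{2D}\,\Psi_{-\epsilon_1}^\dagger\cdots\Psi_{-\epsilon_l}^\dagger\Psi_{-\epsilon_l}\cdots\Psi_{-\epsilon_1}\bigr)}{\Tr_{V(\Lambda_0)}\bigl(x^{2D}\bigr)}.
\]
\end{cor}
Summed over $k$, this is the trace that was evaluated as a multiple contour integral in \cite{JMMN,JM}.

\section{The connection problem for boundary paths}\label{sec3}
We formulate the analogue of \eqref{s1} and \eqref{s0} for the boundary of a box and show that it generically has at most one solution up to scalars. We then show that the Gibbs state and the trace \eqref{trace} are both solutions.

\subsection{Notations}
Fix $n\geq1$ and numbers $\theta_0,\ldots,\theta_{2n-1}\geq0$ with sum $2$. In Subsections \ref{loopvec} and \ref{pss} we allow complex $\lambda$ with $\Re\lambda>0$, and $x^s$ means $e^{-s\lambda}$.

A {\it path} is a map $\eta:\mathbb Z/2n\mathbb Z\to\mathbb Z$ with steps $\epsilon_j=\eta_j-\eta_{j-1}=\pm1$. Let $\mathcal P^i$ be the set of paths with $\eta_0\equiv i$ mod $2$. The involution $\iota\eta=1-\eta$ exchanges $\mathcal P^0$ and $\mathcal P^1$. We put $\bar\eta=\frac12\sum_j\theta_j\eta_j$, and we write $\delta_\eta$ for the indicator function of $\eta$.

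Let $\ell_R$ be the Banach space of functions on $\mathcal P^0$, or on $\mathcal P^1$, with norm $\sum_\eta|G(\eta)|R^{|\eta_0|}$. The constant $R\geq1$ depends only on $n$ and is fixed in Lemma \ref{Kop}.

Match each up-step of a path $\eta$ with the first down-step, in cyclic order, that returns to its starting level. This gives $n$ pairs, the {\it arcs} of $\eta$. An arc $\alpha$ encloses the cyclic interval of indices between its two steps. Let $1_\alpha$ be the indicator of this interval and $\theta(\alpha)$ the sum of the $\theta_j$ over it. For a set $S$ of arcs,
\[
\eta_S=\eta-2\sum_{\alpha\in S}1_\alpha
\]
is again a path.

Paths $\gamma$ with $\min\gamma\geq0$ correspond bijectively to {\it diagrams} in an annulus. A diagram consists of $n$ disjoint arcs joining $2n$ points of the inner boundary, and $L=\min\gamma$ disjoint loops around the annulus. The number $\gamma_j$ counts the curves that separate the $j$th inner boundary interval from the outer boundary.

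\subsection{Loop vectors and the affine Weyl group}\label{loopvec}
Define a bounded operator $A$ on $\ell_R$ by
\[
A\delta_\eta=\sum_S\Bigl(\prod_{\alpha\in S}x^{1+\theta(\alpha)}\Bigr)\delta_{\eta_S},
\]
where $S$ runs over all sets of arcs of $\eta$. For a path $\gamma$ with $L=\min\gamma\geq0$ define the {\it loop vector}
\begin{equation}\label{vgamma}
v_\gamma=AH_\gamma,\qquad H_\gamma=\sum_{j=0}^L\binom Lj x^{2j}\delta_{\gamma-2j}.
\end{equation}
Let $\mathcal L\subset\ell_R$ be the closed linear span of the loop vectors.

\begin{defi}\label{soldef}
A function $G\in\ell_R$ on $\mathcal P^0$ is a solution of the connection problem if $G\in\mathcal L$ and $G\circ\iota\in\mathcal L$.
\end{defi}

\begin{rema}
Put $\widehat G(z)=\sum_\eta G(\eta)z^{\eta_0}v_{\epsilon_1}\otimes\cdots\otimes v_{\epsilon_{2n}}$, with values in the zero weight space of the spin representation. Let $\mathcal U(z)$ be the square matrix with columns $\widehat{v_\gamma}(z)$, where $\min\gamma=0$. After rescaling its columns it is unitriangular at $z=\infty$. Adding a loop multiplies $\widehat{v_\gamma}(z)$ by $z+x^2/z$. So a rapidly decreasing $G\in\mathcal L$ satisfies
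\[
\widehat G(z)=\mathcal U(z)\,\mathcal U(x^2/z)^{-1}\,\widehat G(x^2/z).
\]
The condition $G\circ\iota\in\mathcal L$ gives a similar relation for $z\mapsto x^{-2}/z$. Together they define a cocycle of the affine Weyl group of type $A_1$. Its translation part is a difference equation in the representation parameter, like the dual quantum KZ equations in \cite[\S3.4]{St}. We work with the Laurent coefficients of $\widehat G$.
\end{rema}

\subsection{Power series solutions}\label{pss}
Let $P$ be multiplication by the indicator of $\{\min\eta\geq0\}$. Define $E:P\ell_R\to\ell_R$ by
\[
E\delta_\eta=\begin{cases}\delta_\eta+x^{2L}\delta_{\eta-2L}&\text{if }L=\min\eta>0,\\ \delta_\eta&\text{if }\min\eta=0.\end{cases}
\]

\begin{lem}\label{Kop}
If $R$ is large enough in terms of $n$, then $PAP$ is invertible on $P\ell_R$ whenever $\Re\lambda>0$. The operator $K=AE(PAP)^{-1}P$ is holomorphic in $\lambda$, the operator $(1-P)K$ is compact, and $G=KG$ for all $G\in\mathcal L$.
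\end{lem}
\begin{proof}
Write $A=1+N_0+N_1$. Here $N_0$ collects the terms with $S\neq\emptyset$ that leave $\eta_0$ unchanged, and $N_1$ those that lower $\eta_0$. All coefficients have modulus at most one.

The operator $PN_0P$ has norm at most $2^n$. It strictly lowers paths, and there are $\binom{2n}{n}$ paths with given $\eta_0$, so it is nilpotent of order at most $\binom{2n}n$. Hence $\|(1+PN_0P)^{-1}\|$ is bounded in terms of $n$. Since $\|PN_1P\|\leq2^nR^{-2}$, invertibility and holomorphy follow for large $R$.

For $0\leq L\leq\eta_0$ we have $|\eta_0-2L|\leq\eta_0$. Also $x^{2L}\to0$, and only finitely many paths have a given minimum. So $E-1$ is compact. The operator $(1-P)AP$ has finite rank, because $A$ lowers heights by at most $2n$. Hence $(1-P)K$ is compact.

The symmetry of the binomial coefficients gives $H_\gamma=EPH_\gamma$. As $A$ never raises a height, $PA(1-P)=0$. Therefore $Pv_\gamma=(PAP)PH_\gamma$ and $Kv_\gamma=v_\gamma$. This extends to $\mathcal L$ by continuity.
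\end{proof}

\begin{prop}\label{unique}
For all $\lambda$ outside a discrete subset of the half plane $\Re\lambda>0$, the space of solutions of the connection problem has dimension at most one.
\end{prop}
\begin{proof}
Let $P'$ and $K'$ be the operators on functions on $\mathcal P^0$ obtained by conjugating $P$ and $K$ with $\iota$. Then $P'$ is the indicator of $\{\max\eta\leq1\}$. The only path in $\mathcal P^0$ with values in $\{0,1\}$ is $\eta^\circ=(0,1,\ldots,0,1)$. Hence
\[
1=(1-P)+P(1-P')+PP',\qquad PP'G=G(\eta^\circ)\delta_{\eta^\circ}.
\]
A solution satisfies $G=KG=K'G$. Consequently
\begin{equation}\label{fred}
G=CG+G(\eta^\circ)\delta_{\eta^\circ},\qquad C:=(1-P)K+P(1-P')K'.
\end{equation}
By Lemma \ref{Kop} the operator $C$ is compact and holomorphic in $\lambda$.

Now let $\lambda$ be real and large, and use the unweighted $\ell^1$-norm. In this norm $\|A-1\|\leq2^nx$ and $\|E-1\|\leq x^2$. So $K=P+O(x)$, $K'=P'+O(x)$ and $C=O(x)$. Therefore $1-C$ is injective on $\ell^1$, and hence on $\ell_R\subseteq\ell^1$.

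By the analytic Fredholm theorem $1-C$ is invertible on $\ell_R$ outside a discrete set. There \eqref{fred} gives $G=G(\eta^\circ)(1-C)^{-1}\delta_{\eta^\circ}$.
\end{proof}

For large $\lambda$ the solution is thus a multiple of the convergent series $\sum_jC^j\delta_{\eta^\circ}$. We do not claim that the exceptional set is empty. It will be removed by continuity.

\subsection{The solution given by the Gibbs state}
From now on $\lambda>0$, and the $\theta_j$ are the exterior angles of a box $B$ as in Subsection \ref{VO}. We also allow translates of $B$.

The tiles outside $B$ form closed loops and $n$ arcs ending on $\partial B$. The arcs and the closed loops that surround $B$ form a diagram $\gamma$, with infinity as the outer boundary. Let $N_B(\gamma)>0$ be the sum of \eqref{dlr} over all tilings of $B$. It depends only on the arcs.

Define a finite measure $m_B$ on signed configurations outside $B$ as follows. Take the tiles outside $B$ from $\phi$ and divide by $N_B(\gamma)$. Give the closed loops random signs as before. Give each arc $\alpha$ a sign $s$ with its turning weight, which is $x^{-s(1+\theta(\alpha))/2}$. The height of a site outside $B$ or on $\partial B$ is the sum of the signs of the curves separating it from infinity. Put
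\[
G_B(\eta)=m_B\bigl(h(f_j)=\eta_j\text{ for all }j\bigr).
\]
Summing over the signs gives
\begin{equation}\label{Gloop}
G_B=\sum_\gamma\frac{\phi(\gamma)}{N_B(\gamma)}\,(x\sqrt Q)^{-\min\gamma}\prod_{\alpha}x^{-(1+\theta(\alpha))/2}\;v_\gamma ,
\end{equation}
where $\phi(\gamma)$ is the probability of the diagram $\gamma$. All terms are nonnegative, and $\min\gamma\leq L(f_0)$ has all exponential moments. So the sum converges in $\ell_R$, and $0\neq G_B\in\mathcal L$.

\begin{lem}\label{consistent}
{\bf (i)} $\mu(h|_B=h_0)=w_B(h_0)\,G_B(\partial h_0)$.\\
{\bf (ii)} If $B$ lies in the interior of a box $B'$, then
\[
m_B\bigl(h|_{\partial B}=\eta,\ h|_{\partial B'}=\eta'\bigr)=W(\eta,\eta')\,G_{B'}(\eta').
\]
Here $W(\eta,\eta')$ is the six-vertex partition function of $B'\setminus B$ with these boundary heights.
\end{lem}
\begin{proof}
We prove {\bf (ii)}. Condition on the tiles outside $B'$, with diagram $\gamma'$. By \eqref{dlr} a tiling of $B'\setminus B$ has conditional probability
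\[
\Bigl(\prod\text{tile weights}\Bigr)\sqrt Q^{\,r}\,N_B(\gamma)/N_{B'}(\gamma'),
\]
where $r$ counts the closed loops outside $B$ that meet $B'$. The factor $N_B(\gamma)$ cancels in $m_B$. The sign probabilities turn $\sqrt Q^{\,r}$ into the turning weights of these $r$ loops.

Split all turning weights into their parts outside $B'$ and in $B'\setminus B$. The former are the arc weights of $m_{B'}$. The latter, summed over the tiles, give six-vertex weights by \eqref{cweight}. The same argument, with nothing removed from the outer box, gives {\bf (i)} in view of Proposition \ref{coupling}.
\end{proof}

\begin{prop}\label{Gsol}
For $B=[0,l]\times[0,m]$ the function $G_B$ is a solution of the connection problem.
\end{prop}
\begin{proof}
Since $G_{B+\mathbf e}\in\mathcal L$, it suffices to prove
\begin{equation}\label{Gsym}
G_B(\eta)=G_{B+\mathbf e}(1-\eta)\qquad\text{for all }\eta\in\mathcal P^0.
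\end{equation}
Call $\eta$ admissible if it extends to a height function on the box. For admissible $\eta$, and for any box, \eqref{Gsym} follows from Lemma \ref{consistent}{\bf (i)} and the symmetry \eqref{sym}.

For general $\eta$ take $B'=[-r,r]^2$ with $r$ large. Expand the two sides of \eqref{Gsym} by Lemma \ref{consistent}{\bf (ii)}, using $B'$ and $B'+\mathbf e$. The partition functions $W$ agree, so the terms with $\eta'$ admissible for $B'$ agree.

A path $\eta'$ is admissible if it is $1$-Lipschitz for the graph distance of $B'$. This is automatic for two sites on the same side or on adjacent sides. Sites on opposite sides are at distance at least $2r$. Hence an inadmissible $\eta'$ has $\max|\eta'|>r$.

Under $m_B$ we have $|h(f)|\leq L(f)+n$, and the arc weights and $N_B^{-1}$ are bounded. So the inadmissible terms contribute at most a constant times
\[
\sum_{f\in\partial B'}\phi\bigl(L(f)>r-n\bigr).
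\]
This tends to zero as $r\to\infty$ by \eqref{gen}. The same holds for $m_{B+\mathbf e}$.
\end{proof}

\begin{lem}\label{Gcont}
For fixed $u$ and $\eta$, the value $G_B(\eta)$ is continuous in $\lambda>0$.
\end{lem}
\begin{proof}
Let $\lambda_k\to\lambda$, and let $\psi$ be a subsequential weak limit of the wired measures $\phi_k$. Each $\phi_k$ is stochastically dominated by the finite volume wired measures with the same parameters, and these are continuous in $\lambda$. Hence $\psi$ is dominated by $\phi$. By \eqref{edge} and translation invariance $\psi$ and $\phi$ have the same edge densities. So $\psi=\phi$.

Couple the $\phi_k$ and $\phi$ so that the configurations converge almost surely. Loops are finite, so the loops meeting $B$ eventually agree, and eventually $L_k(f_0)\geq L(f_0)$. By \eqref{gen} we have $\mathbb E[2^{-L_k(f_0)}]\to\mathbb E[2^{-L(f_0)}]$. Hence $L_k(f_0)\to L(f_0)$ in probability, and the law of $\gamma$ converges in total variation.

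By its definition $G_B(\eta)$ is the expectation of a function of $\gamma$ which is continuous in $\lambda$ and locally uniformly bounded. The claim follows.
\end{proof}

\subsection{The solution given by vertex operators}
\begin{prop}\label{Tsol}
The trace $T$ in \eqref{trace} is a solution of the connection problem.
\end{prop}
\begin{proof}
The automorphism of $U$ that exchanges the indices $0$ and $1$ also exchanges the two modules $V(\Lambda_i)$ and the two operators $\Psi_\pm$. It replaces $P_k$ by $P_{1-k}$, since $t_0t_1=q$. So $T\circ\iota$ is the trace \eqref{trace} taken over $V(\Lambda_1)$. It suffices to show that both traces lie in $\mathcal L$, and the argument is the same for both.

Let $U_1$ be the subalgebra generated by $e_1,f_1,t_1^{\pm1}$. The operator $d=D+\frac12\sum_kkP_k$ commutes with $U_1$. By (V1) the subspace $\{d\leq M\}$ is finite dimensional. Insert the projection on this subspace between all factors of \eqref{trace}, and call the result $T_M$. Then $T_M\to T$ pointwise, and
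\[
|T_M(\eta)|\leq\Tr\bigl(P_{\eta_0}x^{\theta_0D}\bigr).
\]
The right hand side has Gaussian decay in $\eta_0$ by (V1). So $T_M\to T$ in $\ell_R$.

The operator $\Psi_\epsilon$ lowers $k$ by $\epsilon$. Hence the factor $x^{\theta_jD}$ acts on the subspace $k=\eta_j$, where it equals $x^{-\theta_j\eta_j/2}x^{\theta_jd}$. Therefore
\[
T_M(\eta)=x^{-\bar\eta}\,\Tr\bigl(P_{\eta_0}F_{\epsilon_1\cdots\epsilon_{2n}}\bigr),
\]
where the $F_{\epsilon_1\cdots\epsilon_{2n}}$ are the components of a $U_1$-intertwiner $F:X\to X\otimes(\mathbb C^2)^{\otimes2n}$ with $X$ finite dimensional. We show that every function of this form is a linear combination of loop vectors.

By complete reducibility we may assume $X=(\mathbb C^2)^{\otimes r}$. By quantum Schur--Weyl duality we may then assume that $F$ is a Temperley--Lieb diagram. Such a diagram is composed of the invariant cup
\[
x^{-1/2}v_+\otimes v_-+x^{1/2}v_-\otimes v_+
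\]
and the invariant cap with the same coefficients. In a matrix element each strand carries labels $\pm1$. Give each region as height the sum of the labels to its left. The weight of a labelling is then the product of the turning weights \eqref{turn}.

The trace glues the $r$ incoming strands to the first $r$ outgoing ones. This produces a picture on a flat cylinder, with height zero along one boundary circle and heights $\eta_j$ along the other. Each contractible loop contributes a factor $\sqrt Q$. The remaining curves form a diagram $\gamma$. Each of its arcs turns by $\pm\pi$, and each of its $L$ loops has total turning angle zero. Up to a constant the trace is therefore
\[
\sum_S\sum_{j=0}^Lx^{|S|}\binom Lj\delta_{\gamma_S-2j}.
\]
For $\eta=\gamma_S-2j$ we have $\bar\gamma-\bar\eta=\sum_{\alpha\in S}\theta(\alpha)+2j$. So multiplying by $x^{-\bar\eta}$ gives $x^{-\bar\gamma}v_\gamma$, by \eqref{vgamma}.
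\end{proof}

\begin{lem}\label{Tcont}
For fixed $u$ and $\eta$, the value $T(\eta)$ is continuous in $\lambda>0$. For every $\lambda$ the function $T$ is not identically zero.
\end{lem}
\begin{proof}
The inner products of the monomial vectors $f_{j_1}\cdots f_{j_r}|i\rangle$ are continuous in $q$. So are the matrix elements of $\Phi_\pm$ between them, since the intertwining relations compute these recursively.

Fix $\lambda$ and choose a basis of monomials in each weight space. The dimensions do not depend on $q$, so each of these remains a basis for nearby parameters. Gram--Schmidt orthonormalisation then identifies the Hilbert spaces along any sequence $\lambda_k\to\lambda$, in such a way that the isometries $\sum_\epsilon\Psi_\epsilon\otimes v_\epsilon$ converge weakly. Isometries that converge weakly to an isometry converge strongly. Continuity of \eqref{trace} follows by dominated convergence, using (V1) and $\theta_0>0$.

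For the second claim put $\widetilde\Psi_\epsilon=x^{-uD}\Psi_\epsilon x^{uD}$, which is bounded by Lemma \ref{bounded}. We suppress the signs and write $\Psi^m$ for a product of $m$ components. Summing \eqref{trace} over $\eta_0$ gives the numbers
\[
\Tr\bigl(x^D\,\widetilde\Psi^l\,\Psi^m\,x^D\,\widetilde\Psi^l\,\Psi^m\bigr).
\]
By (V5), every $\Tr(x^D\Psi^m\widetilde\Psi^lx^D\widetilde\Psi^l\Psi^m)$ is a linear combination of these numbers. Lemma \ref{bounded} gives
\[
\sum_\epsilon\Psi_{-\epsilon}x^D\Psi_\epsilon=x^D=\sum_\epsilon\widetilde\Psi_{-\epsilon}x^D\widetilde\Psi_\epsilon .
\]
Applying this $n$ times, from the middle outwards, shows that $\Tr x^{2D}>0$ is such a linear combination. Hence $T\neq0$.
\end{proof}

\subsection{The link to the six-vertex model}\label{link}
\begin{proof}[Proof of Theorem \ref{main}]
Fix $u$ and $B$. The angles $\theta_j$ do not depend on $\lambda$. By Propositions \ref{Gsol} and \ref{Tsol}, both $G_B$ and $T$ are solutions of the connection problem. Proposition \ref{unique} then gives
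\[
T(\eta)\,G_B(\eta')=T(\eta')\,G_B(\eta)\qquad\text{for all }\eta,\eta'\in\mathcal P^0,
\]
for all $\lambda>0$ outside a discrete set. By Lemmas \ref{Gcont} and \ref{Tcont} this identity holds for every $\lambda>0$, and neither function vanishes identically. Hence $T=Z_BG_B$ with $Z_B\neq0$. Lemma \ref{consistent}{\bf (i)} completes the proof.
\end{proof}

\end{document}
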